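\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[The exponent of torsion]{Bounds for the exponent of torsion in the cohomology of Shimura varieties}
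\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arithmetic group of Hodge type and a lattice of sufficiently regular weight, we prove that the torsion in the cohomology of any normal subgroup of finite index, in degrees up to the middle one, is killed by a constant times the index. For congruence subgroups and every prime $p$, the exponent of its $p$-part is bounded independently of the level away from $p$. At each fixed prime, the first bound holds for all groups of Hermitian type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Lan and Suh \cite{LS12, LS13} asked when the Betti cohomology of a Shimura variety has $p$-torsion. For varieties of PEL type and sufficiently regular coefficients, they showed that there is none up to the middle degree if $p$ is large and prime to the level. At other primes torsion does occur (see \cite{Bo}), and the problem of bounding it has remained open. This paper bounds its exponent at all primes, for congruence and noncongruence covers alike.

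Let $G$ be a simply connected semisimple group over $\Q$, with no $\Q$-factor that is compact over $\mathbb{R}$. Assume that its symmetric space is Hermitian, of complex dimension $d$. We say that $G$ is \emph{of Hodge type} if it is the derived group of a Shimura datum of Hodge type. This covers the types A, B, C, and $\mathrm{D}^{\mathbb{R}}$ \cite[2.3.10]{De}.

Let $\Gamma \subset G(\Q)$ be an arithmetic subgroup, $V$ an algebraic representation of $G$ over $\Q$, and $\Lambda \subset V$ a $\Gamma$-stable lattice. We assume throughout that $V$ is \emph{sufficiently regular}. This means that the highest weight $\lambda$ of each constituent of $V_{\mathbb{C}}$ satisfies
\begin{equation}\label{eq-reg}
(\lambda, \alpha^\vee) \geq
\begin{cases}
2, & \text{if $\alpha$ is a short root of a factor of type B or C}, \\
1, & \text{otherwise},
\end{cases}
\end{equation}
for all simple roots $\alpha$ of the noncompact simple factors of $G_{\mathbb{R}}$.

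For a subgroup $\Gamma' \subset \Gamma$ of finite index, consider the finite permutation group through which $\Gamma$ acts on $\Gamma/\Gamma'$. Let $e_p(\Gamma : \Gamma')$ be the largest size of an orbit of a $p$-subgroup of this group, and put $e(\Gamma : \Gamma') = \prod_p e_p(\Gamma : \Gamma')$. We always have $e_p(\Gamma : \Gamma') \leq [\Gamma : \Gamma']$. If $\Gamma'$ is normal, then $e(\Gamma : \Gamma') = [\Gamma : \Gamma']$.

\begin{theorem}\label{thm-main}
Let $\Sigma$ be a set of primes. Assume that $\Sigma$ is finite or that $G$ is of Hodge type. Then there is an integer $c \geq 1$ such that
\[
c \cdot e_p(\Gamma : \Gamma') \cdot H^i(\Gamma', \Lambda/p^k) = 0
\]
for all $p \in \Sigma$, all $k \geq 1$, all $i < d$, and all subgroups $\Gamma' \subset \Gamma$ of finite index.
\end{theorem}

\begin{corollary}\label{cor-main}
Let $G$ be of Hodge type. There is an integer $c \geq 1$ such that, for every $\Gamma' \subset \Gamma$ of finite index, $c \cdot e(\Gamma : \Gamma')$ kills $H^i(\Gamma', \Lambda)$ for $i < d$ and kills the torsion of $H^d(\Gamma', \Lambda)$. If $\Gamma$ is cocompact, it kills the torsion in every degree. In particular, in these degrees:
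\begin{enumerate}
\item the exponent of the torsion divides $c \cdot [\Gamma : \Gamma']$ if $\Gamma'$ is normal;
\item for arbitrary $\Gamma'$, there is no $p$-torsion for $p > \max(c, [\Gamma : \Gamma'])$.
\end{enumerate}
\end{corollary}

The index of a congruence subgroup can be highly divisible by primes that do not divide its level. Such factors can be removed.

\begin{theorem}\label{thm-cong}
Let $G \subset \mathrm{GL}_r$ be of Hodge type, let $\Gamma = G(\Q) \cap \mathrm{GL}_r(\Z)$, and let $\Gamma(m)$ be its principal congruence subgroup of level $m$. For the subgroups $\Gamma'$ containing $\Gamma(m)$, Corollary \ref{cor-main} holds with $c \cdot m^{\dim G}$ in place of $c \cdot e(\Gamma : \Gamma')$, where $c$ does not depend on $m$ or $\Gamma'$.
\end{theorem}

Thus the exponent of the $p$-primary torsion stays bounded as the level away from $p$ varies, whatever $p$ and the level at $p$ may be.

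\begin{remark}
The rational vanishing below degree $d$ is known \cite{LiS, La}. To our knowledge, the best previous bound for the exponent in this range was the general bound for the order of the torsion, due to Gabber and Soul\'e \cite{So}, which is exponential in $[\Gamma : \Gamma']$. Bergeron and Venkatesh \cite{BV} predict little torsion for Hermitian groups. Their conjecture concerns the order, and our results do not imply it.

For large $p$ prime to $m$, Theorem \ref{thm-cong} extends the torsion-freeness of \cite{LS12, LS13} to Hodge type. Unlike the bound on $p$ in those papers, our constant $c$ is not explicit. For groups not of Hodge type, we do not prove that one constant works for all primes.
\end{remark}

\begin{remark}
The vanishing theorems of Caraiani--Scholze \cite{CS17, CS24} and their extensions, such as \cite{HL}, allow all weights but require localization at a generic system of Hecke eigenvalues. For quasi-split unitary groups, A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} give a quantitative version, in which the annihilator is a Hecke operator at an auxiliary prime. Our annihilator is an integer, so the nongeneric classes are controlled as well.
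\end{remark}

\begin{remark}
Polynomial growth in the level is the right order of magnitude. Indeed, if $\Gamma(m)$ acts trivially on $\Lambda/m$, then $H^1(\Gamma(m), \Lambda)$ contains $m^{-1}\Lambda/\Lambda$.

The restriction on the degree is also needed in the noncompact case. Take $\Gamma = \mathrm{SL}_2(\cO_F)$ with $F$ real quadratic, and take the representation over $F$ of highest weight $(1, 2)$. The third cohomology of the boundary at level $m = 3^n$ surjects onto $\cO_F/(u_m - 1)$, where $u_m$ generates the units congruent to $1$ modulo $m$. The cokernel of restriction to the boundary embeds in the coinvariants $\Lambda_{\Gamma(m)}$, which have exponent $O(m)$. Hence the finite group $H^3(\Gamma(m), \Lambda)$ has exponent growing at least exponentially in $m$.
\end{remark}

\subsection{Overview of the proof}

Let $Y \to X$ be the cover of locally symmetric varieties attached to $\Gamma' \subset \Gamma$, and suppose for the moment that $X$ is compact. We compute the cohomology of $Y$ with coefficients in $\Lambda \otimes \hO^+$.

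The source of vanishing is Bhatt's almost Kodaira theorem \cite{Bh}. It applies to every local system, but only after twisting by a negative line bundle. We remove the twist by tensoring with a finite-dimensional representation. This translation technique is due to Beilinson--Bernstein \cite{BB}. Lan and Pan \cite{LP} combined it with Bhatt's theorem to study rational completed cohomology, and a related shift of weights appears in \cite{LS12, La}. It shows that the complex we want is rationally a retract of a twisted one. Our task is to bound the denominators of the retraction as $Y$ and $p$ vary.

To handle $Y$, we avoid its integral models and work on perfectoid towers over a fixed set of charts of $X$. On the pullbacks of these towers to $Y$, we replace the spectral norm by a fiberwise tensor product norm. Kummer theory shows that the two norms differ by a factor of at most $e_p(\Gamma : \Gamma')$. For the new norm, the local cohomology can be computed with an error that does not depend on $Y$. Since we change norms only once, the final bound is linear.

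To handle $p$, we show that all the remaining errors are killed by $(\zeta_p - 1)^n$ with $n$ independent of $p$. For $p > n + 1$, such errors vanish in a finite abelian group.

Section \ref{sec-bdl} constructs the sheaves and their lattices. Section \ref{sec-norm} studies the tensor norm. Section \ref{sec-kod} contains the vanishing and translation statements, and Section \ref{sec-proof} completes the proofs.

\subsection*{Notation and conventions}

For each $p$ we fix an isomorphism $\mathbb{C} \cong \Qbar_p$, and we write $C$ for the completion of $\Qbar_p$. The roots of unity $\zeta_n = e^{2\pi i/n}$ are used to trivialize Tate twists. Put $\varrho = \zeta_p - 1$, so that $v_p(\varrho) = 1/(p-1)$. An $\cO_C$-module is \emph{almost zero} if the maximal ideal kills it. We write $|\cdot|$ for spectral norms and $R^+$ for the unit ball of $R$. The category $\Rep(H)$ consists of the finite-dimensional algebraic representations of $H$ over $\Qbar$.

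\section{Automorphic bundles and their lattices}\label{sec-bdl}

\subsection{General setup}

The group $G$ is the derived group of a Shimura datum $(\wt{G}, \mathsf{X})$ whose center has the same split rank over $\Q$ and $\mathbb{R}$; see \cite[\S 6.2]{LP}. If $G$ is of Hodge type, we take a datum of Hodge type, together with a symplectic embedding and a self-dual lattice. Fix a neat level $K$, contained in the principal level $12$ in the Hodge type case. Then $\Gamma_K = \wt{G}(\Q)_+ \cap K$ is a congruence subgroup of $G(\Q)$.

\begin{lemma}\label{lem-red}
It suffices to prove Theorem \ref{thm-main} when $\Gamma = \Gamma_K$, the representation $V$ extends to $\wt{G}$, and $K$ stabilizes $\Lambda \otimes \widehat{\Z}$.
\end{lemma}

\begin{proof}
Let $\Gamma_0 \subset \Gamma$ have index $h$. For $\Gamma' \subset \Gamma$ we have $e_p(\Gamma_0 : \Gamma' \cap \Gamma_0) \leq e_p(\Gamma : \Gamma')$, and $h!$ kills the kernel of restriction from $\Gamma'$ to $\Gamma' \cap \Gamma_0$. For $\Gamma' \subset \Gamma_0$, the integer $e_p(\Gamma : \Gamma')$ divides $h! \, e_p(\Gamma_0 : \Gamma')$. So the theorem depends only on the commensurability class of $\Gamma$.

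Changing $\Lambda$ only changes $c$. Finally, each irreducible representation of $G$ occurs in an irreducible representation of $\wt{G}$, and the restriction of the latter to $G$ is isotypic.
\end{proof}

We make these assumptions from now on. Let $X = \Gamma \backslash \mathsf{X}^+$, and let $j: X \to \overline{X}$ be a smooth projective toroidal compactification with simple normal crossings boundary, defined over $\Qbar$. In the Hodge type case, we choose it to map to a toroidal compactification of the Siegel variety.

Let $\cX$ be the log adic space attached to $\overline{X}_C$. Its points off the boundary are called \emph{interior}. A subgroup $\Gamma'$ defines a finite Kummer \'etale cover $f: \cY \to \cX$. Sheaves and cohomology on these spaces refer to the pro-Kummer \'etale site of \cite{DLLZ1}, unless we say otherwise. Local systems on $X_C$ extend to that site \cite[Thm.~4.6.1]{DLLZ1}, and $\underline{\Lambda}$ denotes the $\Z_p$-local system attached to $\Lambda$.

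For an interior point $x$ of rank one, with completed residue field $K_x$, the wild inertia group of $K_x$ permutes the geometric fiber of $f$. Let $\epsilon_p(\Gamma')$ be the largest size of an orbit, as $x$ varies. It is a power of $p$, and
\begin{equation}\label{eq-eps}
\epsilon_p(\Gamma') \mid e_p(\Gamma : \Gamma').
\end{equation}

Let $M \subset \wt{G}_{\Qbar}$ be the centralizer of a Hodge cocharacter. Let $\mathfrak{n}$ be the abelian subalgebra of $\operatorname{Lie} \wt{G}_{\Qbar}$ that lowers Hodge degrees by one, and put $N = \exp(\mathfrak{n})$ and $P = NM$. We view $\Rep(M)$ as a subcategory of $\Rep(P)$.

Each $W \in \Rep(M)$ gives a canonically extended automorphic bundle $\cW$ on $\overline{X}$, and this is a tensor functor \cite{Ha}. The Kodaira--Spencer map identifies the log tangent bundle with the bundle attached to $\mathfrak{n}$. For $W \in \Rep(P)$, the action of $\mathfrak{n}$ therefore defines a nilpotent log Higgs field on the bundle $\cW$ attached to $W|_M$. If $W \in \Rep(\wt{G})$, this Higgs bundle is the graded object of the filtered log connection attached to $W$.

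By multiplying finitely many constants, we reduce Theorem \ref{thm-main} to the following two cases, which we treat together.
\begin{itemize}
\item[] \emph{Case I.} The set $\Sigma$ consists of one prime.
\item[] \emph{Case II.} The group $G$ is of Hodge type, and $\Sigma = \{ p > p_0 \}$ for a large $p_0$.
\end{itemize}

\subsection{Toric towers}

We cover $\cX$ by finitely many affinoids $U_a$, for $a \in A$. Each has coordinates $T_1, \ldots, T_d$ defining an \'etale map to a product of closed unit discs and unit circles, and its boundary is given by $T_1 \cdots T_d = 0$.

In Case I, we take these maps to be composites of rational embeddings and finite \'etale maps \cite[Ex.~3.1.13]{DLLZ1}. After refining by rational subsets for a projective embedding, we may assume that $U_a \cap U_{a'}$ is rational in $U_a$.

In Case II, we spread out $\overline{X}$ to a smooth projective scheme over $\cO_E[1/p_0!]$, for a number field $E$, together with its boundary and an affine cover with \'etale coordinates. We take the $U_a$ to be the generic fibers over $C$ of the $p$-adic completions of these affines. In particular, $A$ does not depend on $p$.

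Let $\wt{U}_a \to U_a$ be obtained by adjoining $T_i^{1/n}$ for all $i$ and $n$. Its Galois group is the profinite completion of $\Delta_a = \bigoplus_{i=1}^d \Z\gamma_i$, where $\gamma_i$ multiplies $T_i^{1/n}$ by $\zeta_n$. For nonempty $I \subset A$, put $U_I = \bigcap_{a \in I} U_a$ and $\Delta_I = \prod_{a \in I} \Delta_a$. Let $\wt{U}_I$ be the fiber product over $\cX$ of the $\wt{U}_a$ with $a \in I$. Set
\[
R_I = \cO(U_I), \quad S_I = \cO(\cY \times_{\cX} U_I), \quad \wt{R}_I = \hO(\wt{U}_I), \quad \wt{S}_I = \hO(\cY \times_{\cX} \wt{U}_I).
\]

We use the following standard facts \cite[\S\S 5.3, 5.4, 6.1]{DLLZ1}. For $a \in I$, the tower $\wt{U}_a|_{U_I}$ is log affinoid perfectoid. So are its pro-finite \'etale covers $\wt{U}_I$ and $\cY \times_{\cX} \wt{U}_I$. On all three, the higher cohomology of $\hO^+$ is almost zero. Moreover, as Banach modules,
\begin{equation}\label{eq-dec}
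\hO(\wt{U}_a|_{U_I}) = \widehat{\bigoplus}_{q \in (\Q \cap [0,1))^d} R_I T^q.
\end{equation}
Fix an integer $b$ such that all the projections $\mathrm{pr}_q$ in \eqref{eq-dec} have norm at most $|\varrho|^{-b}$ for the spectral norms. In Case I it exists by the open mapping theorem. In Case II we can take $b = 0$, since each layer of the tower has a smooth formal model.

\subsection{Bundles attached to representations of $P$}

Let $\cO\mathbb{C}$ be the logarithmic Hodge--Tate period sheaf of \cite[\S 2]{DLLZ2}. Over $\wt{U}_a$ it is a polynomial ring $\hO[y_1, \ldots, y_d]$, with Higgs field $\sum_i (\partial/\partial y_i) \, d\log T_i$ and with $\gamma_i(y_l) = y_l - \delta_{il}$. (A different sign convention would not affect anything below.)

For $W \in \Rep(P)$, let $\wt{W}$ be the kernel of the total Higgs field on $\cW \otimes \cO\mathbb{C}$. Let $\theta_i$ be the section corresponding to $T_i \, \partial/\partial T_i$ of the bundle attached to $\mathfrak{n}$. Over $\wt{U}_a$ we have
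\begin{equation}\label{eq-loc}
\wt{W} = \exp\Bigl(-\sum_i y_i \theta_i\Bigr)(\cW \otimes \hO).
\end{equation}
Let $\xi \in H^1(P, \mathfrak{n})$ be the class of the cocycle that is trivial on $M$ and equals $\log$ on $N$.

\begin{proposition}\label{prop-functor}
The assignment $W \mapsto \wt{W}$ is an exact tensor functor to locally free $\hO$-modules, with the following properties.
\begin{enumerate}
\item On $\Rep(M)$ it is $W \mapsto \cW \otimes \hO$.
\item On $\Rep(\wt{G})$ it is the attached $p$-adic local system tensored with $\hO$.
\item The image of $\xi$ in $H^1(\Delta_a, \wt{\mathfrak{n}}(\wt{U}_a))$ is the class of $\gamma_i \mapsto \theta_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (2) is the graded form of the de Rham comparison for automorphic local systems \cite[\S 3.2 and Thm.~5.3.1]{DLLZ2}, which have unipotent boundary monodromy. The rest follows from \eqref{eq-loc}, under which $\gamma_i$ acts on $\cW \otimes \hO$ as $\exp(\theta_i) \otimes \gamma_i$.
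\end{proof}

Part (3) is a form of the computation of the geometric Sen operator by Pan \cite{Pa} and Rodr\'iguez Camargo \cite{RC}. In the Hodge type case, we use in (2) the comparison induced by the universal abelian scheme. It respects Hodge tensors by \cite{Bl} (see \cite[\S 2.3]{CS17}), and it extends over the boundary by the uniqueness of canonical extensions.

\subsection{Bounded families}

From now on, all objects are families indexed by the triples $(p, \Gamma', k)$, where $p \in \Sigma$, the subgroup $\Gamma' \subset \Gamma$ has finite index, and $k \geq 1$. We suppress the index. A family of $\cO_C$-modules, or of sheaves of such, is \emph{negligible} if it is killed by $\varrho^n$ for a single $n$. For a family $F$ of modules, put
\[
\langle F \rangle = \Bigl(\prod_{(p, \Gamma', k)} F\Bigr)[1/\varrho].
\]
This functor is exact and kills negligible families. It commutes with the cohomology of finitely generated free abelian groups, which is computed by Koszul complexes. The ring $\mathbf{C} = \langle \cO_C \rangle$ is a $\Qbar$-algebra, since an algebraic number is integral at almost all primes. Put
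\[
\mathbf{R}_I = \langle R_I^+ \rangle, \quad \mathbf{S}_I = \langle S_I^+ \rangle, \quad \wt{\mathbf{R}}_I = \langle \wt{R}_I^+ \rangle, \quad \wt{\mathbf{S}}_I = \langle \wt{S}_I^+ \rangle.
\]
In both cases the choice of charts gives a morphism $\operatorname{Spec} \mathbf{R}_I \to \overline{X}$ over $\Qbar$. For $W \in \Rep(M)$, let $\mathbf{W}_I$ be the pullback of $\cW$, a finite projective $\mathbf{R}_I$-module.

By a \emph{lattice} in an $\hO$-vector bundle we mean a locally free $\hO^+$-submodule that generates it. A lattice induces lattices on subbundles and quotient bundles, since an $\hO$-point of a Grassmannian is locally an $\hO^+$-point. For fixed $p$, any two lattices are commensurable, as $\cX$ is quasi-compact.

Each $W \in \Rep(P)$ is a subquotient of a representation of $\wt{G}$ defined over $\Q$. Choose such a presentation and a $K$-stable lattice. By Proposition \ref{prop-functor}(2), this gives a lattice $\wt{W}^+ \subset \wt{W}$. We take $\wt{V}^+ = \underline{\Lambda} \otimes \hO^+$.

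Modulo negligible families, $W \mapsto \wt{W}^+$ is an exact tensor functor, independent of the choices. To see this, note that any finite collection of presentations, morphisms, and exact sequences spreads out to almost all $p$. For almost all $p$, the lattices involved are then attached to one $P(\hO^+)$-torsor, because an $\hO$-point of the projective scheme $\wt{G}/P$ is locally an $\hO^+$-point. At the finitely many other primes we use commensurability.

The next statement is the only place where Theorem \ref{thm-main} needs the Hodge type hypothesis.

\begin{proposition}\label{prop-lat}
For $W \in \Rep(M)$, let $\cW^+ \subset \cW \otimes \hO$ be a family of lattices that, for all but finitely many $p$, comes from spreading out $\cW$. Then $\varrho^n \cW^+ \subset \wt{W}^+ \subset \varrho^{-n} \cW^+$ for some $n$ independent of $p \in \Sigma$.
\end{proposition}

\begin{proof}
We may discard finitely many primes, so we are in Case II. The assertion passes to tensor products, duals, direct sums, and direct summands.

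Let $B \to X$ be the principally polarized abelian scheme given by the symplectic embedding. Let $H$ be the faithful representation of $\wt{G}$ corresponding to its first cohomology. Then $H|_M = H_0 \oplus (H_0^\vee \otimes \tau)$, where $H_0$ corresponds to $H^1(B, \cO)$ and the character $\tau$ corresponds to $\Q(-1)$. The assertion is clear for $\tau$. Since $M$ is reductive, it remains to treat the quotient $H_0^\vee$ of $H^\vee$.

We may take the spread-out lattice for $H_0^\vee$ to be the lattice $\omega^+$ of invariant differentials of the semi-abelian degeneration of $B^\vee$. For odd $p$, the integral Hodge--Tate map
\[
T_p B \otimes \hO^+ \to \omega^+
\]
extends over the toroidal boundary, and its cokernel is killed by $\varrho$; see \cite[Thm.~II.1.1]{Far} and \cite[\S 1]{PS}.

After inverting $p$, this map agrees up to sign with $\wt{H}^\vee \to \wt{H}_0^\vee$ at the classical points of good reduction \cite[Prop.~4.15]{Sc2}. It then agrees everywhere. Indeed, by \eqref{eq-dec}, a function of norm one on $\wt{U}_a$ reduces to a nonzero function on the smooth special fiber of a finite layer, so it cannot vanish above all those points. The image of $T_p B \otimes \hO^+$ is therefore the lattice attached to $H_0^\vee$, and it lies between $\varrho\omega^+$ and $\omega^+$.
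\end{proof}

\begin{corollary}\label{cor-mod}
For $W \in \Rep(P)$, put $\wt{\mathbf{W}}_I = \langle \wt{W}^+(\wt{U}_I) \rangle$. This is an exact tensor functor to finite projective $\wt{\mathbf{R}}_I$-modules with semilinear $\Delta_I$-action. For $W \in \Rep(M)$ it equals $\mathbf{W}_I \otimes_{\mathbf{R}_I} \wt{\mathbf{R}}_I$. Moreover, $\wt{W}^+$ has negligible higher cohomology on $\cY \times_{\cX} \wt{U}_I$, and
\[
\langle \wt{W}^+(\cY \times_{\cX} \wt{U}_I) \rangle = \wt{\mathbf{W}}_I \otimes_{\wt{\mathbf{R}}_I} \wt{\mathbf{S}}_I.
\]
\end{corollary}

\begin{proof}
Let $W \in \Rep(M)$. Write $\cW$ as a direct summand of a free module, over $R_I$ in Case I and over the corresponding affine open of $\overline{X}$ in Case II. By Proposition \ref{prop-lat}, modulo negligible families, $\wt{W}^+|_{U_I}$ is the same summand of a free $\hO^+$-module of fixed rank. So the assertions about its cohomology on $\wt{U}_I$ and on $\cY \times_{\cX} \wt{U}_I$ follow from those for $\hO^+$. A general $W$ is a successive extension of objects of $\Rep(M)$, and everything follows by induction on its length.
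\end{proof}

\section{Tensor norms on finite covers}\label{sec-norm}

\subsection{An estimate over valued fields}

Let $F \subset \Omega$ be complete real-valued extensions of $C$, with $\Omega$ algebraically closed. Let $L$ be a finite \'etale $F$-algebra. Besides its spectral norm, $L \otimes_F \Omega$ has the tensor norm
\[
\|z\|_F = \inf \Bigl\{ \max_i |l_i| |\omega_i| : z = \sum_i l_i \otimes \omega_i \Bigr\}.
\]

\begin{lemma}\label{lem-field}
Let $\epsilon$ be the largest size of an orbit of the wild inertia group of $F$ on $\Hom_F(L, \Omega)$. Then $|z| \leq \|z\|_F \leq |\epsilon|^{-1} |z|$.
\end{lemma}

\begin{proof}
The first inequality is clear. Say that a finite \'etale $F$-algebra $B$ has \emph{width at most $\delta$} if there are finitely many $u_i, v_i \in B$ such that
\[
|u_i| |v_i| \leq \delta \qquad \text{and} \qquad z = \sum_i u_i \Tr(v_i z) \quad \text{for all $z \in B$}.
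\]
The identity persists on $B \otimes_F F'$ for any complete extension $F'$. It shows that the tensor norm there is at most $\delta$ times the spectral norm.

Bounds for the width multiply in towers, and a common bound for finitely many algebras is a bound for their product. An unramified extension has width at most $1$, by using dual bases of its valuation ring. A Kummer extension $F(t)$ of degree $n$, with $t^n \in F$, has width at most $|n|^{-1}$, by using $u_i = t^i$ and $v_i = t^{-i}/n$ for $0 \leq i < n$.

Choose a finite Galois extension of $F$ in $\Omega$ that splits $L$, and let $F_1$ be the fixed field of its wild inertia group. As $F$ contains all roots of unity, $F_1/F$ is an unramified extension followed by Kummer extensions of degree prime to $p$. So it has width at most $1$. The spectral norm on $L_1 = L \otimes_F F_1$ is therefore the tensor norm, and $\|z\|_F = \|z\|_{F_1}$ on $L \otimes_F \Omega = L_1 \otimes_{F_1} \Omega$.

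Each factor of $L_1$ has degree dividing $\epsilon$ over $F_1$. It is a tower of Kummer extensions of degree $p$, because subgroups of finite $p$-groups are subnormal. So $L_1/F_1$ has width at most $|\epsilon|^{-1}$, which proves the second inequality.
\end{proof}

\subsection{Cohomology of the unit ball}

\begin{construction}
Let $\wt{x}: \wt{R}_I \to \Omega$ be a continuous $C$-algebra homomorphism, with $\Omega$ as above, lying over an interior point $x \in U_I$. Put $L_x = S_I \otimes_{R_I} K_x$. The fiber of $\wt{S}_I$ at $\wt{x}$ is $L_x \otimes_{K_x} \Omega$. Define
\[
\|z\| = \sup_{\wt{x}} \|z(\wt{x})\|_{K_x}, \qquad Q_I = \{ z \in \wt{S}_I : \|z\| \leq 1 \}, \qquad \mathbf{Q}_I = \langle Q_I \rangle.
\]
Then $Q_I$ is a $\Delta_I$-stable subring containing $\wt{R}_I^+$ and $S_I^+$. For $I \subset J$, restriction maps $Q_I$ to $Q_J$.
\end{construction}

At each finite layer, spectral norms are attained over the Shilov boundary of $U_I$, which consists of interior points. Hence Lemma \ref{lem-field} gives
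\begin{equation}\label{eq-sand}
\epsilon_p(\Gamma') \, \wt{S}_I^+ \subset Q_I \subset \wt{S}_I^+.
\end{equation}
In particular, $Q_I$ is $p$-adically complete. The following proposition refines the local calculation of Faltings \cite{Fal} and Scholze \cite{Sc1}. Its point is that the error is independent of the cover.

\begin{proposition}\label{prop-loc}
Let $a \in I$, and let $\Delta_a$ act trivially on $S_I^+$. For every $i$, the inflation map $H^i(\Delta_a, S_I^+) \to H^i(\Delta_I, Q_I)$ has negligible kernel and cokernel. Consequently,
\[
H^i(\Delta_a, \mathbf{S}_I) \cong H^i(\Delta_I, \mathbf{Q}_I) \qquad \text{and} \qquad H^i(\Delta_a, \mathbf{R}_I) \cong H^i(\Delta_I, \wt{\mathbf{R}}_I).
\]
\end{proposition}

\begin{proof}
The last isomorphism is the case of the trivial cover. Write $U = U_I$, $R = R_I$, and $S = S_I$. Let $R_n = R[T_1^{1/n}, \ldots, T_d^{1/n}]$ be the $n$-th layer of $\wt{U}_a|_U$. Let $S_n$ be the ring of its pullback to $\cY$, formed in the Kummer \'etale site. Let $R_\infty$ and $S_\infty$ be the completed unions.

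\emph{Step 1: reduction to one tower.} Let $\Delta'$ be the kernel of $\Delta_I \to \Delta_a$. Its invariants in $Q_I$ are $Q_\infty = Q_I \cap S_\infty$. We claim that $H = H^i(\Delta', Q_I)$ is almost zero for $i > 0$.

By \eqref{eq-sand}, $Q_I/p$ is a discrete module for the profinite completion of $\Delta'$, and its continuous cohomology is its $\Delta'$-cohomology. This is a colimit of cohomology groups of finite groups $\mathrm{Gal}(R'/R_\infty)$, where $R'$ is finite \'etale over $R_\infty$, with coefficients in semilinear $R'^+$-modules. In positive degree these groups are killed by $\Tr(R'^+)$, so they are almost zero by almost purity. Thus $H/pH$ is almost zero, and $p^{1/2}H = pH$. The module $p^{1/2}H$ is derived $p$-complete and $p$-divisible, hence zero. So $H = H/pH$, and the claim follows. We may therefore replace $(\Delta_I, Q_I)$ by $(\Delta_a, Q_\infty)$.

\emph{Step 2: the eigenspace decomposition.} Let $S^{(q)} \subset \bigcup_n S_n$ be the subspace on which $\Delta_a$ acts by the same character as on $T^q$. Then $S^{(0)} = S$, and $S_n$ is the direct sum of the $S^{(q)}$ with $nq \in \Z^d$. We claim that every $z = \sum_q z_q$ in $S_n$ satisfies
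\begin{equation}\label{eq-orth}
\|z\| \leq \max_q |z_q| \leq |\varrho|^{-b} \|z\|.
\end{equation}
Since $T_1 \cdots T_d \, T^{-q} z_q$ lies in $S$, each $z_q(\wt{x})$ is a pure tensor. So $\|z_q\| = |z_q|$, which gives the first inequality.

For the second, fix $q$, and choose a Shilov point $x$ of $U$ over which $|z_q|$ is attained. Let $B = R_n \otimes_R K_x$, with its spectral norm $|\cdot|_x$. The Shilov points correspond to the irreducible components of the reduction of $U$. So there is $g \in R^+$ of absolute value $1$ at $x$ and less than $1$ at the other Shilov points. For $r \in R_n$ we have $|r|_x = \lim_l |g^l r|$. As $\mathrm{pr}_q$ is $R$-linear, it follows that
\[
|\mathrm{pr}_q(r)|_x \leq |\varrho|^{-b} |r|_x.
\]
The quotients $r/h$, with $h \in R$ nonzero at $x$, are dense in $B$. Hence $\mathrm{pr}_q$ has norm at most $|\varrho|^{-b}$ on $B$.

The same bound then holds for $1 \otimes \mathrm{pr}_q$ on $L_x \otimes_{K_x} B$ with its tensor norm. That norm is the maximum of the tensor norms at the geometric points of $B$, and all those points extend to $\wt{R}_I$. Applying $1 \otimes \mathrm{pr}_q$ to the image of $z$ gives $|z_q| \leq |\varrho|^{-b} \|z\|$, as claimed.

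After completion, \eqref{eq-orth} says that
\[
\varrho^b Q_\infty \subset \widehat{\bigoplus}_q S^{(q),+} \subset Q_\infty.
\]

\emph{Step 3: the nontrivial eigenspaces.} Group the nonzero $q$ according to the first $i$ with $q_i \neq 0$. On each corresponding summand, $\gamma_i - 1$ acts as $\zeta - 1$ for a root of unity $\zeta \neq 1$, and $\zeta - 1$ divides $\varrho$ in $\cO_C$. So on their completed sum, $\varrho$ is the product of $\gamma_i - 1$ and an equivariant endomorphism. It therefore kills the $\Delta_a$-cohomology. Only $S^{(0),+} = S^+$ remains.
\end{proof}

\section{Kodaira vanishing and translation}\label{sec-kod}

Choose a maximal torus of $M$ and positive roots of $\wt{G}$ that include the roots in $\mathfrak{n}$. Let $\varpi$ be the sum of the fundamental weights of $G$ attached to the simple roots in $\mathfrak{n}$. There is one such root in each noncompact factor. Extend $-\varpi$ to a character $\chi$ of $M$, and let $\cL$ be the attached line bundle on $\overline{X}$.

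\subsection{Bhatt's vanishing theorem}

We use the middle perversity, for which a local system placed in degree $-d$ on a smooth variety of dimension $d$ is perverse. The following is the almost Kodaira vanishing theorem \cite[\S 11.2]{Bh} for projective space; see also \cite[\S 2.1]{LP}.

\begin{theorem}[Bhatt]\label{thm-bhatt}
Let $F$ be a bounded constructible complex of $\Z/p^k$-modules on $\mathbb{P}^n_C$ lying in ${}^pD^{\geq 0}$. Then the \'etale cohomology of $F \otimes_{\Z_p} \cO^+(-1)$ on the associated adic space is almost zero in negative degrees.
\end{theorem}

\begin{corollary}\label{cor-kod}
For any family $\mathbb{F}$ of $\Z_p$-local systems on $X_C$ and any $i < d$, the family $H^i(\cX, \mathbb{F}/p^k \otimes (\wt{\chi}^+)^{-1})$ is negligible.
\end{corollary}

\begin{proof}
We use the covering argument of \cite[\S 2]{LP}, keeping track of its degree. Some power $\cL^h$ with $h \geq 1$ descends to a very ample bundle on the minimal compactification \cite[\S\S 3.1--3.2]{La}. Fix a general basis $s_0, \ldots, s_n$ of its sections over $\Qbar$. By Proposition \ref{prop-lat}, we may replace $\wt{\chi}^+$ by the lattice
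\[
\cL^+ = \{ s : |s^h| \leq \max_l |s_l| \},
\]
which is already defined and locally free on the \'etale site. By \cite[Lem.~4.5.8 and Thm.~4.6.1]{DLLZ1}, the group to be studied is
\[
H^i_{\mathrm{\acute{e}t}}\bigl(\cX, Rj_*(\mathbb{F}/p^k) \otimes (\cL^+)^{-1}\bigr).
\]

Let $\pi: \overline{Z} \to \overline{X}$ be the finite flat cover, of degree $h^{n+1}$, obtained by extracting $h$-th roots of the $s_l$. By Bertini's theorem, $Z = \pi^{-1}(X)$ is smooth. The roots define a morphism $\phi: \overline{Z} \to \mathbb{P}^n$ that is quasi-finite on $Z$ and satisfies $\phi^*\cO^+(1) = \pi^*\cL^+$.

Multiplication by the fixed integer $h^{n+1}$ on $\mathbb{F}/p^k$ factors through $\pi_*\pi^*(\mathbb{F}/p^k)$, by the trace map. So it suffices to treat the latter sheaf. Apply the primitive comparison theorem for proper morphisms \cite[Thm.~3.13]{Sc2} to $\pi$ and to $\phi$. The resulting group is almost isomorphic to
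\[
H^i_{\mathrm{\acute{e}t}}\bigl(\mathbb{P}^n_C, R(\phi|_Z)_*\pi^*(\mathbb{F}/p^k) \otimes \cO^+(-1)\bigr).
\]
The complex $\pi^*(\mathbb{F}/p^k)[d]$ is perverse on $Z$, and direct image under a quasi-finite morphism is left $t$-exact \cite[2.2.5]{BBD}. Theorem \ref{thm-bhatt} now applies.
\end{proof}

\subsection{The translation step}

Let $V_0 \in \Rep(\wt{G})$ be irreducible of lowest weight $\chi$, so that there is a $P$-equivariant surjection $V_0 \to \chi$. Choose a representation $V_1$ defined over $\Q$ that surjects onto $V_0$ over $\Qbar$. We obtain a surjection in $\Rep(P)$
\[
V' = V \otimes V_1 \otimes \chi^{-1} \to V.
\]

\begin{lemma}\label{lem-trans}
The map $H^i(N, V') \to H^i(N, V)$ is surjective for all $i$.
\end{lemma}

\begin{proof}
We may replace $V_1$ by $V_0$ and assume that $V$ is irreducible over $\Qbar$, with highest weight $\lambda$. We restrict all weights to $G$.

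A root $\beta$ in a noncompact factor contains the simple root $\alpha_0$ of $\mathfrak{n}$ in that factor with coefficient $0$ or $\pm 1$. Hence $|(\varpi, \beta^\vee)| \leq (\alpha_0, \alpha_0)/(\beta, \beta)$. The weights of $V_0$ lie in the convex hull of the Weyl orbit of $-\varpi$. By \eqref{eq-reg}, it follows that $\lambda + \nu$ is dominant for every weight $\nu$ of $V_0$.

Let $D$ be the kernel of $V_0 \otimes \chi^{-1} \to \Qbar$. Its weights are the $\nu + \varpi$ with $\nu \neq -\varpi$ a weight of $V_0$. We must show that the $M$-equivariant connecting map
\[
H^i(N, V) \to H^{i+1}(N, V \otimes D)
\]
is zero. Let $\rho$ be the half-sum of the positive roots. By Kostant's theorem, the constituents of the source have highest weights $w(\lambda + \rho) - \rho$, with $w$ in the Weyl group. The target is a subquotient of $H^{i+1}(N, V) \otimes D$ as an $M$-module. So its constituents have highest weights $w'(\lambda + \rho) - \rho + \nu + \varpi$, with $\nu \neq -\varpi$.

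A common constituent would give
\[
w(\lambda + \rho - w^{-1}\varpi) = w'(\lambda + \rho + w'^{-1}\nu).
\]
Both weights in parentheses are strictly dominant. Therefore $w = w'$ and $\nu = -\varpi$, a contradiction.
\end{proof}

Since $M$ is reductive, we have
\begin{equation}\label{eq-ext}
\Ext^i_P(E, W) = \Hom_M(E, H^i(N, W))
\end{equation}
for $E \in \Rep(M)$ and $W \in \Rep(P)$. Put $E^i = H^i(N, V)$. The identity maps of the $E^i$ define a morphism
\begin{equation}\label{eq-u}
u: \bigoplus_i E^i[-i] \to V
\end{equation}
in $D^b(\Rep(P))$. By Lemma \ref{lem-trans} and the semisimplicity of $\Rep(M)$, the morphism $u$ factors through $V' \to V$.

\section{Bounds for torsion}\label{sec-proof}

\subsection{A retraction}

For $W \in \Rep(P)$, consider the complexes of group cochains
\[
\Phi_I(W) = C^\bullet(\Delta_I, \wt{\mathbf{W}}_I \otimes_{\wt{\mathbf{R}}_I} \mathbf{Q}_I), \qquad \Psi_I(W) = C^\bullet(\Delta_I, \wt{\mathbf{W}}_I \otimes_{\wt{\mathbf{R}}_I} \wt{\mathbf{S}}_I).
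\]
They form diagrams indexed by the nonempty subsets $I \subset A$. Let $\Phi(W)$ and $\Psi(W)$ be the total complexes of the associated alternating \v{C}ech complexes. These constructions are exact in $W$ by Corollary \ref{cor-mod}. So they extend to $D^b(\Rep(P))$, already at the level of diagrams.

On $p$-adically complete continuous modules, the cohomology of $\Delta_I$ equals the continuous cohomology of its profinite completion. By Corollary \ref{cor-mod} and descent along the $\wt{U}_I \to U_I$, we obtain
\begin{equation}\label{eq-psi}
\Psi(W) \cong \langle R\Gamma(\cY, \wt{W}^+) \rangle \qquad \text{in } D(\mathbf{C}).
\end{equation}

For $E \in \Rep(M)$, the submodule of invariants gives a map of complexes $\mathbf{E}_I \otimes_{\mathbf{R}_I} \mathbf{S}_I \to \Phi_I(E)$. Composing it with the maps induced by extension classes yields
\[
\beta^i_W: \bigoplus_E \Ext^i_P(E, W) \otimes_{\Qbar} (\mathbf{E}_I \otimes_{\mathbf{R}_I} \mathbf{S}_I) \to H^i(\Phi_I(W)),
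\]
where $E$ runs over the irreducible representations of $M$.

\begin{lemma}\label{lem-beta}
The map $\beta^i_W$ is an isomorphism for all $i$, $I$, and $W \in \Rep(P)$.
\end{lemma}

\begin{proof}
The maps $\beta^i$ form a morphism of $\delta$-functors. By the five lemma, we may assume that $W \in \Rep(M)$. Then $H^i(N, W) = W \otimes \wedge^i\mathfrak{n}^\vee$. By \eqref{eq-ext} and Corollary \ref{cor-mod}, the map $\beta^i_W$ is the tensor product of $\mathbf{W}_I$ with the map for the trivial representation. So we may take $W$ trivial.

Write $\mathbf{n}_I$ for the $\mathbf{R}_I$-module attached to $\mathfrak{n}$, and fix $a \in I$. By Proposition \ref{prop-loc}, the map in question is
\[
\wedge^i \mathbf{n}_I^\vee \otimes_{\mathbf{R}_I} \mathbf{S}_I \to H^i(\Delta_a, \mathbf{S}_I) = \wedge^i \Hom(\Delta_a, \mathbf{R}_I) \otimes_{\mathbf{R}_I} \mathbf{S}_I.
\]
It is $\mathbf{S}_I$-linear, and it respects cup products because $W \mapsto \wt{\mathbf{W}}_I$ is a tensor functor. In degree one it is contraction with the image of $\xi$ in
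\[
H^1(\Delta_I, \mathbf{n}_I \otimes_{\mathbf{R}_I} \wt{\mathbf{R}}_I) = \Hom(\Delta_a, \mathbf{n}_I).
\]
This image can be computed one index at a time, since $\mathbf{R}_I$ embeds in the product of the $R_I$. By Proposition \ref{prop-functor}(3), it is $\gamma_i \mapsto \theta_i$. The $\theta_i$ form a basis of $\mathbf{n}_I$, as we see by pulling back the Kodaira--Spencer isomorphism to $\operatorname{Spec} \mathbf{R}_I$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop-fact}
Let $\epsilon \in \mathbf{C}$ be the element with components $\epsilon_p(\Gamma')$. In $D(\mathbf{C})$, multiplication by $\epsilon$ on $\Psi(V)$ factors through $\Psi(V')$.
\end{proposition}

\begin{proof}
The morphism \eqref{eq-u} gives a morphism in the derived category of diagrams
\[
\bigoplus_i (\mathbf{E}^i_I \otimes_{\mathbf{R}_I} \mathbf{S}_I)[-i] \to \bigoplus_i \Phi_I(E^i)[-i] \to \Phi_I(V).
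\]
For each $I$ it induces the maps $\beta^i_V$ on cohomology, so it is an isomorphism by Lemma \ref{lem-beta}. It factors through the diagram $\Phi_I(V')$, because $u$ factors through $V'$. After totalization, $\Phi(V') \to \Phi(V)$ therefore has a right inverse $\sigma$.

By \eqref{eq-sand}, multiplication by $\epsilon$ maps $\wt{\mathbf{S}}_I$ to $\mathbf{Q}_I$, compatibly with the group actions and with restriction. The required factorization is
\[
\Psi(V) \xrightarrow{\epsilon} \Phi(V) \xrightarrow{\sigma} \Phi(V') \to \Psi(V') \to \Psi(V). \qedhere
\]
\end{proof}

\subsection{Proofs of Theorem \ref{thm-main} and Corollary \ref{cor-main}}

Tensor the factorization in Proposition \ref{prop-fact} with the two-term complex $\mathbf{C} \to \mathbf{C}$ given by the element with components $p^k$. By \eqref{eq-psi}, multiplication by $\epsilon$ on $\langle H^i(\cY, \wt{V}^+/p^k) \rangle$ factors through $\langle H^i(\cY, \wt{V'}^+/p^k) \rangle$.

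For $i < d$ the latter module is zero. This is Corollary \ref{cor-kod} for $\mathbb{F} = \underline{\Lambda} \otimes \underline{\Lambda}_1 \otimes f_*\Z_p$, where $\Lambda_1$ is a $K$-stable lattice in $V_1$. By the primitive comparison theorem and purity \cite[Thms.~6.2.1 and 4.6.1]{DLLZ1}, and the comparison with Betti cohomology, the former module is $\langle H^i(\Gamma', \Lambda/p^k) \otimes \cO_C \rangle$. So this module is killed by $\epsilon$.

For each triple $(p, \Gamma', k)$, choose an element of maximal order $p^s$ in the finite group $H^i(\Gamma', \Lambda/p^k)$. These elements form one element of the module just considered. Hence there is a single $n$ such that $\varrho^n \epsilon_p(\Gamma')$ kills all of them after tensoring with $\cO_C$. This means that
\[
s \leq v_p(\epsilon_p(\Gamma')) + \frac{n}{p-1}
\]
for every triple. Take one $n$ that works for all $i < d$, and let
\[
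c = \prod_{p \in \Sigma} p^{\lfloor n/(p-1) \rfloor},
\]
which is a finite product. As $s$ is an integer, we conclude that
\begin{equation}\label{eq-final}
c \cdot \epsilon_p(\Gamma') \cdot H^i(\Gamma', \Lambda/p^k) = 0 \qquad (i < d).
\end{equation}
Together with \eqref{eq-eps} and Lemma \ref{lem-red}, this proves Theorem \ref{thm-main}.

The groups $H^i(\Gamma', \Lambda)$ are finitely generated, and there are exact sequences
\[
0 \to H^i(\Gamma', \Lambda)/p^k \to H^i(\Gamma', \Lambda/p^k) \to H^{i+1}(\Gamma', \Lambda)[p^k] \to 0.
\]
Letting $p$ and $k$ vary gives Corollary \ref{cor-main} in degrees at most $d$.

If $\Gamma$ is cocompact, we may assume that it is neat, as in Lemma \ref{lem-red}. Then $H^i(\Gamma', \Lambda/p^k)$ is dual to $H^{2d-i}(\Gamma', \Lambda^\vee/p^k)$. Since $V^\vee$ is also sufficiently regular, Theorem \ref{thm-main} holds for $i > d$ as well, and the same exact sequences finish the proof. \qed

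\subsection{Proof of Theorem \ref{thm-cong}}

Now $\Gamma = G(\Q) \cap \mathrm{GL}_r(\Z)$. Choose $K$ small enough that $\Gamma_K \subset \Gamma$. As in Lemma \ref{lem-red}, we may replace $\Gamma'$ by $\Gamma' \cap \Gamma_K$. By \eqref{eq-final} and the proof of Corollary \ref{cor-main}, it suffices to show that $\epsilon_p(\Gamma')$ divides $c' m^{\dim G}$ for a constant $c'$.

Let $x$ be an interior point of rank one, and choose $m_0 \in \{3, 4\}$ prime to $p$. The abelian variety $B_x$ defines a $K_x$-point of the Siegel moduli scheme of level $m_0$. Over $\Z_p[\zeta_{m_0}]$, this scheme has a smooth projective compactification with relative normal crossings boundary \cite[IV.6.7, V.5.8]{FC}. The point extends to a point of the compactification with values in the valuation ring of $K_x$.

The prime-to-$p$ torsion of the universal abelian scheme is finite \'etale off the boundary, and the generic points of the boundary have characteristic zero. By Abhyankar's lemma \cite[XIII, \S 5]{SGA1}, it is trivialized \'etale locally by extracting roots of the boundary equations, of order prime to $p$. Hence the wild inertia group of $K_x$ acts trivially on $T_\ell B_x$ for all $\ell \neq p$. As the symplectic representation is faithful, its image in $G(\Q_\ell)$ is trivial for all $\ell \neq p$.

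Put $v = v_p(m)$. It follows that $\epsilon_p(\Gamma')$ divides the order of the image of $G(\Q_p) \cap \mathrm{GL}_r(\Z_p)$ in $\mathrm{GL}_r(\Z/p^v)$. For almost all $p$, the closure of $G$ in $\mathrm{GL}_{r, \Z_p}$ is reductive, and the $p$-part of this order is at most $p^{v \dim G}$. For each of the remaining primes the order is $O(p^{v \dim G})$, because the group is a compact $p$-adic Lie group of dimension $\dim G$. This gives the constant $c'$. \qed

\end{document}
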